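\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newcommand{\qed}{\hfill $\Box$}
\newcommand{\sm}{\setminus}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\Cl}{\operatorname{Cl}}
\newtheorem{fact}{Fact}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}
\newtheorem{obse}{Observation}

\title{Maximum Independent Sets for $S_{1,t,t}$-Free Graphs in Randomized Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a connected graph $F$, the Maximum Independent Set (MIS) problem is NP-hard on $F$-free graphs unless $F$ is a path or a subdivided claw $S_{i,j,k}$. The remaining cases are conjectured to be tractable. Quasi-polynomial algorithms are known for all of them, but the polynomial algorithms in the literature reach only $P_6$ and the fork $S_{1,1,2}$. We show that for every fixed $t$, MIS can be solved in randomized polynomial time for $S_{1,t,t}$-free graphs, also with vertex weights given in unary. No restriction on cliques, bicliques or degrees is needed. Thus, up to randomization, the only connected graphs $F$ left open are the subdivided claws whose three legs all have length at least two.
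\end{abstract}

Keywords: Graph algorithms; Maximum Independent Set problem; subdivided claws; $S_{1,t,t}$-free graphs; randomized polynomial time; representative sets.

\section{Introduction}

A set of vertices is {\em independent} if it spans no edge. The Maximum Weight Independent Set (MWIS) problem is to find a heaviest independent set in a vertex-weighted graph, and MIS is its unweighted case. A graph is {\em $F$-free} if it has no induced copy of $F$. We write $P_k$ for the path on $k$ vertices, and $S_{i,j,k}$ for the tree obtained by gluing paths with $i$, $j$ and $k$ edges at a common end, its {\em center}.

By a result of Alekseev \cite{Ale}, MIS is NP-hard for $F$-free graphs unless every component of $F$ is a path or some $S_{i,j,k}$. Whether all other cases are polynomial is the central question of the area. For connected $F$, polynomial algorithms are known for the claw $S_{1,1,1}$ \cite{Min,Sbi}, the fork $S_{1,1,2}$ \cite{LM}, $P_5$ \cite{LVV} and $P_6$ \cite{GKPP}. Quasi-polynomial algorithms are known for all paths \cite{GL} and for all remaining $F$ \cite{GLMPPR}.

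Further polynomial cases require a second forbidden graph. Brandst\"adt and Mosca \cite{BM} solved MWIS for ($P_7$,triangle)-free graphs, and Chudnovsky et al.\ \cite{CCKPR} replaced the triangle by any clique. Very recently, Chudnovsky and Rz\k{a}\.zewski \cite{CR} solved it for ($S_{t,t,t},K_{s,s}$)-free graphs; their paper lists the general question as open.

In this paper we show that {\em MIS can be solved in randomized polynomial time for $S_{1,t,t}$-free graphs, for every fixed $t$}. The same holds for MWIS with weights in unary. Randomness is used only to make the optimum unique.

As in \cite{BM}, the algorithm deletes neighborhoods and solves bipartite instances. It also solves matching problems. Let $I$ be the optimum. The proof has three parts.
\begin{enumerate}
\item We decompose the graph along separators that avoid $I$. Each separator has a part that can be guessed and a part $U$ that cannot. The set $U$ has no large independent subset whose vertices have disjoint neighborhoods in $I$. The decomposition may be deep, but the sets $U$ are nested only to bounded depth (Lemma~\ref{structure}).
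\item We keep lists of partial solutions. Given a suitable reference solution, a polynomial of bounded degree tests whether a partial solution avoids $U$. Gaussian elimination then shortens the list without knowing $U$ (Lemma~\ref{filter}).
\item The bounded nesting allows us to find the references in a bounded number of steps (Lemma~\ref{compress}).
\end{enumerate}

Several ideas come from earlier work. Lemma~\ref{hit} is a variant of a hitting lemma of Hajebi and Spirkl \cite{HS} for $K_{s,s}$-free graphs, and its proof is in the style of \cite{CSS}. Separators between two small sets, and the deletion of interfaces in strip decompositions, are used in \cite{CR}. Lemma~\ref{gyarfas} combines the Gy\'arf\'as path \cite{Gya} with the path cutting of \cite{Maj}. The extremal choice in Fact~\ref{extend} is inspired by Farber's count of maximal independent sets \cite{Far}. Shortening lists by linear algebra is the rank-based approach of \cite{BCKN}.

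\section{Notations and preliminary results}

Fix $t\ge2$, and let $G=(V,E)$ be $S_{1,t,t}$-free with $n$ vertices. We identify a vertex set $X$ with the subgraph it induces. The set $N(X)$ consists of the vertices outside $X$ with a neighbor in $X$, and $N[X]=N(X)\cup X$. A vertex {\em sees} its neighbors and {\em misses} the other vertices. Two sets {\em touch} if they intersect or an edge joins them. A {\em leg} of $v$ is an induced path on $t$ vertices, not containing $v$, of which $v$ sees exactly the first.

A number is {\em bounded} if it is at most a function of $t$ and of numbers already assumed bounded. {\em Many} means more than a suitable bounded number.

For bipartite $X$, a maximum weight independent set $\opt(X)$ can be computed in polynomial time by network flow. We also use the following results.

\begin{theo}[\cite{MVV}]\label{isolation}
Let a nonempty family of subsets of an $n$-element set be given. If the elements receive independent uniform values from $\{1,\ldots,2n\}$, then with probability at least $1/2$ exactly one member has maximum total value.
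\end{theo}

\begin{theo}[\cite{DSW}]\label{dsw}
Suppose that a hypergraph with nonempty edges has no $\nu$ disjoint edges, and no $\lambda$ edges such that each pair of them shares a vertex lying in none of the others. Then its edges can be hit by a number of vertices depending only on $\nu$ and $\lambda$.
\end{theo}

An {\em extended strip decomposition} of a graph $G'$ consists of a {\em host} graph $H$ and a partition of $V(G')$ into possibly empty {\em atoms} $\eta(x)$, $\eta(xy)$, $\eta(xyz)$, indexed by the vertices, edges and triangles of $H$. Each $\eta(xy)$ has two subsets $\eta(xy,x)$ and $\eta(xy,y)$, its {\em interfaces} at $x$ and at $y$. Distinct interfaces at the same host vertex are complete to each other. Every other edge between distinct atoms joins $\eta(x)$ to $\eta(xy,x)$, or $\eta(xyz)$ to $\eta(xy,x)\cap\eta(xy,y)$. The {\em particles} are the sets $\eta(x)$, the sets $\eta(xyz)$, and for each edge $xy$ the sets
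\begin{gather*}
A_{xy}^{\emptyset}=\eta(xy)\sm(\eta(xy,x)\cup\eta(xy,y)),\qquad
A_{xy}^{x}=\eta(x)\cup(\eta(xy)\sm\eta(xy,y)),\\
A_{xy}^{xy}=\eta(x)\cup\eta(y)\cup\eta(xy)\cup\textstyle\bigcup_z\eta(xyz).
\end{gather*}
A vertex $v$ is {\em peripheral} if $\{v\}$ is the interface at a host vertex of degree one.

\begin{theo}[\cite{CS,CPPT}, as stated in \cite{Maj}]\label{esd}\mbox{}
\begin{enumerate}
\item[$(i)$] Given $G'$ and $Z\subseteq V(G')$ with $|Z|\ge2$, one can find in polynomial time either an induced tree containing three vertices of $Z$, or an extended strip decomposition in which all vertices of $Z$ are peripheral.
\item[$(ii)$] No particle touches three pairwise non-touching induced paths each of which has a peripheral end.
\end{enumerate}
\end{theo}

For all $Q\subseteq V$ and $Z\subseteq N(Q)$ with $|Q|\le 8t+4$ and $2\le|Z|\le6$, apply $(i)$ to $G'=G-(N[Q]\sm Z)$. The resulting decompositions are called {\em listed}.

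A {\em selection} assigns to each host edge a subset of its ends, using no host vertex twice. Its particles are the corresponding edge particles, together with the vertex and triangle particles that are not part of these. They pairwise do not touch. Every independent set is covered by the particles of its own selection, which assigns $x$ to $xy$ when the set meets $\eta(xy,x)$.

Given a value for each particle, a selection of maximum total value can be found by weighted matching \cite{CPPT}. For each host edge $xy$, add a new vertex adjacent to $x$ and $y$. Weight the three edges of this triangle by the gains of choosing $A^x_{xy}$, $A^y_{xy}$ and $A^{xy}_{xy}$, relative to the empty selection.

\begin{obse}\label{subdiv}
$G$ has no induced $1$-subdivision of a large complete graph or of a large balanced complete bipartite graph.
\end{obse}

\begin{fact}\label{fork}
Let $p_1\ldots p_m$ be an induced path with $m>t$. Let $x,x'$ be nonadjacent vertices outside it whose only neighbor on it is $p_1$. Let $y$ be a vertex outside it which sees $x$, misses $x'$, and misses the last $t$ vertices of the path. Then every leg of $y$ touches $\{x,x',p_1,\ldots,p_m\}$.
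\end{fact}

{\bf Proof.} Suppose some leg does not. If $y$ sees some $p_j$ with $j\ge2$, take the largest $j$. Then $y$ is the center of an $S_{1,t,t}$ with short leg $x$. Otherwise $p_1$ is such a center, with short leg $x'$. One long leg starts with $p_2$, and the other starts with $y$ if $y$ sees $p_1$, and with $x$ if not. \qed

\medskip
From now on, $I$ is a maximal independent set of $G$.
\begin{itemize}
\item A set $C$ is {\em closed} if $N(C)\cap I=\emptyset$.
\item Sets $X,X'$ are {\em remote} if $X\cup(N(X)\cap I)$ and $X'\cup(N(X')\cap I)$ do not touch. Thus distinct vertices outside $I$ are remote if and only if they are nonadjacent and have no common neighbor in $I$.
\item For $A\subseteq I$ and $U\subseteq V\sm I$, let $\nu_A(U)$ be the maximum size of an independent subset of $U$ in which no two vertices have a common neighbor in $A$. Put $\nu=\nu_I$, and call $U$ {\em tame} if $\nu(U)$ is bounded. Note that $\nu(U)\le\nu_A(U)$.
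\end{itemize}
Theorem~\ref{dsw} and Observation~\ref{subdiv} give:

\begin{obse}\label{dominate}
Every tame independent set is contained in $N(R)$ for some $R\subseteq I$ of bounded size.
\end{obse}

Consider a listed decomposition of $G'$. If at least two interfaces at the host vertex $x$ are nonempty, let $\Sigma_x$ be the union of those that avoid $I$. Otherwise let $\Sigma_x=\emptyset$. Put $\Sigma_T=\bigcup_{x\in T}\Sigma_x$, and $\Sigma=\Sigma_{V(H)}$.

\begin{fact}\label{local}\mbox{}
\begin{enumerate}
\item[$(i)$] Every component of $G'-\Sigma$ lies in a particle.
\item[$(ii)$] For $u\in V(G')$ there is a set $T(u)$ of at most six host vertices such that every component of $G'-\Sigma_{T(u)}$ touching $u$ is a component of $G'-\Sigma$.
\item[$(iii)$] Let $A\subseteq I\cap V(G')$ and $U\subseteq V(G')\sm I$. There are a set $T$ of at most $6\nu_A(U)$ host vertices and a union $B$ of components of $G'-\Sigma_T$, each a component of $G'-\Sigma$, with $U\subseteq \Sigma_T\cup B$.
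\end{enumerate}
\end{fact}

{\bf Proof.} At most one interface at $x$ meets $I$. So at most one nonempty interface at $x$ is left out of $\Sigma_x$, and we say that it {\em survives} at $x$. In $G'-\Sigma$, distinct edge atoms therefore do not touch, and each vertex or triangle atom has neighbors in at most one edge atom. This gives $(i)$.

For $(ii)$, let $T_0$ be the set of at most three host vertices indexing the atom of $u$. Take the host edges inside $T_0$ and those whose interface survives at a vertex of $T_0$. Let $T(u)$ consist of $T_0$ and the ends of these edges. By the same reasoning, a path of $G'-\Sigma_{T(u)}$ starting in $N[u]$ meets only the atoms of these edges among all edge atoms. On those atoms $\Sigma_{T(u)}$ and $\Sigma$ coincide.

For $(iii)$, start with $T=B=\emptyset$. While some $u\in U$ lies outside $\Sigma_T\cup B$, add $T(u)$ to $T$, and add to $B$ the components given by $(ii)$. The chosen vertices are independent and have no common neighbors in $A$. \qed

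\medskip
The {\em basic sets} are the singletons, the sets $N(y)\cap N(y')$ (allowing $y=y'$), and the following sets. For each host vertex with at least two nonempty interfaces in a listed decomposition, take the union of all these interfaces, and the unions of all but one. There are polynomially many basic sets, and they do not depend on $I$.

A set is {\em $c$-explicit} if its complement is a union of at most $c$ basic sets. It is {\em $c$-cheap} if it is a union of at most $c$ basic sets disjoint from $I$. We omit $c$ when it is bounded. Each $\Sigma_x$ is $1$-cheap.

\section{MWIS for $S_{1,t,t}$-free graphs}

Sections \ref{sec:hit}--\ref{sec:two} are purely structural and hold for every maximal independent set $I$. In Sections \ref{sec:hit} and \ref{sec:pat}, a closed set $V_0$ is fixed.

\subsection{Hitting small connected sets}\label{sec:hit}

Let $s\ge2$ be bounded. An {\em $s$-anchored set} is one of the following:
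\begin{itemize}
\item a set $N(x)$ with $x\in I\cap V_0$, whose {\em anchor} is $x$;
\item the common neighborhood of $s$ vertices of $V_0\sm I$, its {\em anchors}, no two of which have a common neighbor in $I$.
\end{itemize}
An anchored set is contained in a $1$-cheap set. A set is {\em $c$-thin} if it is contained in the union of $c$ $s$-anchored sets and a set $U$ with $\nu(U)\le c$. It is {\em thin} if $c$ is bounded.

\begin{lemm}\label{hit}
Let $\mathcal Y$ be a family of connected subsets of $V_0$ of bounded size $p$ or less, none contained in $I$. If $\mathcal Y$ does not have many pairwise remote members, then a thin set meets all its members.
\end{lemm}

{\bf Proof.} Replace each member by a $p$-tuple listing its vertices outside $I$, with repetitions. This does not change remoteness. For a family $\mathcal Y$ of tuples with at most $p$ entries, let $\tau(\mathcal Y)$ be the least $c$ such that a $c$-thin set meets all members. This function is monotone and subadditive. Let $\mathcal Y[M]$ be the family of members remote from $M$.

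Let $h$ be large in terms of $s$ and $t$, and let $y_1,\ldots,y_h\in V_0\sm I$ be pairwise remote. The vertices outside $I$ that are remote from no $y_i$ form a thin set. Indeed, delete the $y_i$ and the common neighbors of any $s$ of them. If many pairwise remote vertices were left, then many of them would miss the same $h-s+1$ vertices $y_i$ and share a neighbor in $I$ with each. This contradicts Observation~\ref{subdiv}. By the pigeonhole principle:
\begin{quote}
$(*)$ Given $ph$ pairwise remote vertices of $V_0\sm I$, the members of $\mathcal Y$ remote from none of them have bounded $\tau$.
\end{quote}

We claim that for all $q\le p$ and $c$ there is a $C$ with this property: if $\tau(\mathcal Y)>C$, and $\mathcal M$ is a family of $q$-tuples with $\tau(\mathcal M)>C$, then $\tau(\mathcal Y[M])>c$ for some $M\in\mathcal M$.

For $q=1$, the family $\mathcal M$ contains $ph$ pairwise remote vertices, and $(*)$ applies. For $q>1$, write tuples as $(M',z)$, where $z$ is the last entry. We choose $(M_i',z_i)\in\mathcal M_{i-1}$ for $i=1,\ldots,ph$, keeping $\tau$ large on both
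\[
\mathcal Y_i=\mathcal Y[M'_1\cup\dots\cup M'_i]\quad\text{and}\quad \mathcal M_i=\mathcal M[\{z_1,\ldots,z_i\}].
\]
This is possible. By induction, the tuples whose part $M'$ would make $\tau(\mathcal Y_i)$ too small have bounded $\tau$. By the case $q=1$, so do the tuples whose entry $z$ would make $\tau(\mathcal M_i)$ too small. The $z_i$ are pairwise remote, so $(*)$ gives $\tau(\mathcal Y_{ph}[z_i])>c$ for some $i$. This proves the claim.

If $\tau(\mathcal Y)$ is large, repeated use of the claim with $\mathcal M=\mathcal Y$ yields many pairwise remote members. \qed

\medskip
A separator with long paths on both sides needs no tame part.

\begin{lemm}\label{explicit}
Let $V_1\subseteq V_0$ be closed and let $U\subseteq V_1$ be thin. Suppose that for every $z\in U$ there are two components $B$ of $V_1\sm U$ with the following property. For every set $T$ of at most six vertices of $U\cup(N(U)\cap I)$, some induced path starts at $z$, continues in $B$, and ends with $t$ vertices of $B$ that do not touch $T$. Then $U$ is covered by a bounded number of $s$-anchored sets.
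\end{lemm}

{\bf Proof.} Let $z\in U$. It has legs in both of its components, so all its neighbors in $I$ lie in these two components. We claim that its neighbors in $I\cap B$ have at most two distinct neighborhoods in $U$, for either component $B$.

Suppose $x_1,x_2,x_3$ have distinct neighborhoods. Let $T$ consist of them and of three vertices of $U$ distinguishing the three pairs. Take a shortest path $zp_1\ldots p_m$ as in the hypothesis. Each $x_a$ sees some $p_i$, since otherwise $z$ is the center of an $S_{1,t,t}$. By minimality, the last such $p_i$ is $p_1$ or $p_2$. Hence two of the $x_a$ have the same last neighbor $p_i$. Some $y\in T\cap U$ sees exactly one of these two, and $y$ has a leg in a component other than $B$. This contradicts Fact~\ref{fork} for $p_i\ldots p_m$.

Thus at most four sets $N(x)$ with $x\in I$ cover $z$ and all vertices of $U$ that share a neighbor in $I$ with $z$.

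Start with the anchored sets witnessing that $U$ is $c$-thin. While some $z\in U$ is uncovered, choose it and add its four sets. Add also the common neighborhood of any $s$ chosen vertices. No two chosen vertices have a common neighbor in $I$, and each sees fewer than $s$ earlier ones. So they form an $s$-colorable graph whose independent sets have size at most $c$. The process stops after at most $sc$ steps. \qed

\subsection{Patterns}\label{sec:pat}

Let $X\subseteq V_0\sm I$. Put $p_0=t+1$ and $s_0=2$, and for $1\le j\le t+1$ put
\[
s_j=8p_{j-1}+1,\qquad r_j=8s_j,\qquad p_j=(r_j+1)(p_{j-1}+3t+4).
\]
A {\em $0$-pattern} is a single vertex $\sigma$ of $X$, and $\rho(\sigma)=\emptyset$. For $j\ge1$, a {\em $j$-pattern} is a connected set $\sigma\subseteq V_0$ of size at most $p_j$ that meets $X$. It comes with $r_j$ pairwise remote subsets of size at most $p_{j-1}$, its {\em parts}. We let $\rho(\sigma)$ be the set of vertices outside $\sigma$ that touch at least $s_j$ parts. We require:
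\begin{itemize}
\item for $j\le t$, that the parts be $(j-1)$-patterns, and that $\sigma$ be their union with a connected set $\Xi$ which touches each part $Z$ and avoids each $\rho(Z)$;
\item for $j=t+1$, property (D): if $v\notin\sigma$ touches $\sigma$ but not the part $Z$, then some induced path in $\sigma\cup\{v\}$ starts at $v$ and ends with $t$ vertices of $Z$.
\end{itemize}
A vertex of $I$ touches at most one part. The set $\rho(\sigma)$ is covered by a bounded number of $s_j$-anchored sets.

\begin{fact}\label{deep}
The construction given for $j\le t$, carried out for $j=t+1$, yields property {\rm (D)}.
\end{fact}

{\bf Proof.} By induction on $j$, every $v\notin\sigma\cup\rho(\sigma)$ touching a $j$-pattern $\sigma$ built in this way starts an induced path with $j+1$ further vertices, all in $\sigma$. This is clear for $j=0$. For $j\ge1$, let $Z$ be any part not touched by $v$. Take a shortest path in $\sigma\cup\{v\}$ from $v$ to a vertex $v'$ touching $Z$. Then $v'\in\Xi\sm Z$, so $v'\notin\rho(Z)$, and the path continues with $j$ vertices of $Z$. The same step for $j=t+1$ gives (D). \qed

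\medskip
The {\em rank} of $X$ in $V_0$ is the largest $j$ for which a $j$-pattern exists. It is $-1$ if $X=\emptyset$. Let $K(\sigma,S)$ be the union of the components of $V_0\sm S$ that touch $\sigma$.

\begin{lemm}\label{siblings}
Let $j\ge0$ be the rank. Put $r=r_{j+1}$ if $j\le t$, and $r=3$ otherwise. For pairwise remote $j$-patterns $\sigma_1,\ldots,\sigma_r$, there is a union $S$ of a bounded number of $s_j$-anchored sets such that no $y\in V_0\sm\bigcup_l(\sigma_l\cup\rho(\sigma_l))$ has a neighbor in every $K(\sigma_l,S)$.
\end{lemm}

{\bf Proof.} Let $V_1=V_0\sm\bigcup_l\rho(\sigma_l)$. This set is closed and contains every $\sigma_l$. We let $S$ cover the sets $\rho(\sigma_l)$ and the separators constructed below.

\medskip
{\bf Case 1: $j\le t$.} Fix $l$, and layer $V_1$ by distance from $N[\sigma_l]\cap V_1$. Consider the induced paths on $t+1$ vertices that start in layer $t+2$ and otherwise lie in higher layers.

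There are no $r_{t+1}$ pairwise remote such paths. Otherwise, join their first vertices to $\sigma_l$ by shortest paths and take them as parts. The result is a $(t+1)$-pattern, since each part is attached to the rest only at its first vertex.

By Lemma~\ref{hit}, a thin set within layers $t+2,\ldots,2t+2$ separates layer $0$ from layer $3t+4$. Take a minimal such set. Its vertices have induced paths to both of these layers, in different components. The last $t$ vertices of these paths do not touch layers $t+1,\ldots,2t+3$. So Lemma~\ref{explicit} applies.

Now each $K(\sigma_l,S)$ lies in the layers below $3t+4$ of its own layering. A vertex $y$ with a neighbor in all of them is joined to every $\sigma_l$ by a short path in $V_1$. The union of these paths serves as $\Xi$ in a $(j+1)$-pattern, using Fact~\ref{deep} if $j=t$. This contradicts the definition of $j$.

\medskip
{\bf Case 2: $j=t+1$.} Fix two of the patterns, $\sigma$ and $\sigma'$. Consider the induced paths in $V_1\sm(\sigma\cup\sigma')$ whose first vertex is the only one touching $\sigma$, and which either have $t+1$ vertices, or have fewer and touch $\sigma'$ exactly at their last vertex.

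Suppose many of them are pairwise remote. We may assume that they have the same length and that their first vertices have the same neighbors in $\sigma$.
\begin{itemize}
\item If they have $t+1$ vertices, three of them give an $S_{t,t,t}$.
\item Suppose they have between $2$ and $t$ vertices. Let $x,x'$ be the first vertices of two of them, and let $y$ follow $x$. By (D), $x$ starts a long path into $\sigma$, and $y$ has a leg along its own path and into $\sigma'$. This contradicts Fact~\ref{fork}.
\item Suppose they are single vertices. These lie outside $I$ and have distinct neighbors in $I$, which we may assume to lie outside $\sigma\cup\sigma'$. Each such neighbor touches at most one of $\sigma,\sigma'$. It touches at least one, since otherwise it is the short leg of an $S_{1,t,t}$. So two of them, $x$ and $x'$, have the same nonempty neighborhood in (say) $\sigma$. Let $y$ be the single vertex that sees $x$. Apply (D) to $x$ and a part touched by neither $x$ nor $y$. Since $y$ has a leg in $\sigma'$, this again contradicts Fact~\ref{fork}.
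\end{itemize}
By Lemma~\ref{hit}, a thin subset of $V_1\sm(\sigma\cup\sigma')$ separates $\sigma$ from $\sigma'$ in $V_1$. Take a minimal one, $U$, and let $z$ and $T$ be as in Lemma~\ref{explicit}. Follow a shortest path from $z$ through the component of $\sigma$ to a vertex $v$ touching $\sigma$. Each vertex of $T\cup\{v\}$ touches fewer than $s_j$ parts, so some part is touched by none of them. By (D) the path continues into that part. The same holds for $\sigma'$, so Lemma~\ref{explicit} applies.

Do this for all three pairs. Then the sets $\sigma_l\cup K(\sigma_l,S)$ pairwise do not touch. By (D), a vertex $y$ as in the statement would have a leg in each of them, giving an $S_{t,t,t}$. \qed

\begin{lemm}\label{reset}
Let $X$ have rank $j\ge0$ in $V_0$. There are $y\in X$, cheap sets $S,S'$ and a tame set $U$ such that $K(\{y\},S)\sm(S'\cup U)$ contains no $j$-pattern. All bounds depend only on $t$.
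\end{lemm}

{\bf Proof.} Let $r$ be as in Lemma~\ref{siblings}, and let $c$ be $\binom{2r-1}{r}$ times the bound given there. Choose a $j$-pattern $\sigma$ and a union $S$ of at most $c$ $s_j$-anchored sets so that $K=K(\sigma,S)$ is as small as possible. Let $S_1$ be the cheap set of all vertices that see two anchors of the same one of these sets.

We claim that $K\sm S_1$ does not contain many pairwise remote $j$-patterns. Suppose it does, and discard those containing an anchor.

Let $\sigma'$ be one of the remaining patterns. Each anchored set of $S$ has an anchor outside $\rho(\sigma')$. This is clear for an anchor in $I$, and for $j=0$. Otherwise each vertex of $\sigma'$ sees at most one of the $s_j$ anchors. So at most $r_jp_{j-1}/s_j<s_j$ of them lie in $\rho(\sigma')$.

By the pigeonhole principle, the same choice of anchors works for many patterns. Set one of these patterns aside, and add a vertex $y^*\in X$ of it to the chosen anchors.

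Order the other patterns. For each $r$-subset $T$ of them, let $S_T$ be given by Lemma~\ref{siblings}. Color $T$ by recording, for each chosen anchor, the position in $T$ of a pattern $\sigma'$ such that the anchor has no neighbor in $K(\sigma',S_T)$. By Ramsey's theorem there are $2r-1$ patterns all of whose $r$-subsets have the same color. Let $\sigma^*$ be the middle one, and let $S^*$ be the union of the sets $S_T$ over these $r$-subsets.

The pattern $\sigma^*$ occupies every position in some such $T$. Hence no chosen anchor has a neighbor in $K^*=K(\sigma^*,S^*)$. So $K^*$ avoids $S$, and since $\sigma^*\subseteq K$, we get $K^*\subseteq K$. Moreover, $K^*$ avoids the neighbors of $y^*$ in $I$, which lie in $K$. This contradicts the choice of $K$ and proves the claim.

By Lemma~\ref{hit}, a thin set meets all $j$-patterns in $K\sm S_1$. Take $y\in\sigma\cap X$, and enlarge all anchored sets to $1$-cheap sets. \qed

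\subsection{The decomposition}

Let $a\ge1$ be such that the set $S$ in Lemma~\ref{reset} is always $a$-cheap, and let $k$ be sufficiently large in terms of $t$. A {\em $c$-region} of a closed set $V_0$ is a component of $V_0\sm S$ for a $c$-cheap $S$. A {\em region} is a $k$-region. Regions are closed, and $V_0$ has polynomially many of them.

Let $\mathcal L$ be a family of vertex sets that contains all subsets of its members. Define $\Cl_j(V_0,\mathcal L)$ as the least family $\mathcal C\supseteq\mathcal L$ that contains all subsets of its members, and contains a region $D$ whenever one of the following holds.
\begin{enumerate}
\item[(R1)] For some $k$-cheap $S$, all components of $D\sm S$ are in $\mathcal C$.
\item[(R2)] For some listed decomposition, $D$ does not touch its set $Q$, and all components of $D\sm\Sigma$ are in $\mathcal C$.
\item[(R3)] $j\ge1$, and for some $k$-cheap $S$ and some $U$ with $\nu(U)\le k$, all components of $V_1=D\sm(S\cup U)$ are in $\Cl_{j-1}(V_1,\mathcal C)$.
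\end{enumerate}
A vertex $y\in V_0$ is {\em resolved} for $\mathcal C$ if there is an $a$-cheap set $S(y)$ such that all components of $V_0\sm S(y)$ touching $y$ are in $\mathcal C$. Put $S(Q)=\bigcup_{y\in Q}S(y)$.

\begin{lemm}\label{gyarfas}
Let $\mathcal C=\Cl_j(V_0,\mathcal L)$. If all vertices of $V_0$ are resolved for $\mathcal C$, then all components of $V_0$ are in $\mathcal C$.
\end{lemm}

{\bf Proof.} Call the members of $\mathcal C$ {\em good}. Put $b=8t+6$, $c_2=a(8t+4)+6$ and $c_1=2c_2+ab$.

\medskip
{\em Claim.} Let $P$ be an induced path in $V_0$, and let $K'$ be a component of $V_0\sm N[P]$ in which all $c_1$-regions are good. Then every $(c_1+a)$-region $R\subseteq K'$ is good.

\medskip
First note:
\begin{quote}
$(**)$ If a $2c_2$-region $M$ touches at most $b$ vertices of $P$, then all components of $R\cap M$ are good.
\end{quote}
Indeed, delete $S(v)$ for the touched vertices $v$. The components left of $M$ are $c_1$-regions. Those touching $P$ are good, and those that meet $R$ and do not touch $P$ lie in $K'$. Now apply (R1).

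We prove by induction on the subpath $P'$ of $P$ that, if a $c_2$-region $M$ touches $P$ only within $P'$, then all components of $R\cap M$ are good. The case $P'=P$ gives the Claim. By $(**)$ we may assume $|P'|>b$.

Let $Q$ consist of the vertices of $P$ at distance at most $t$ along $P$ from an end of $P$ or of $P'$. The set $P\sm Q$ has at most three components, called {\em segments}. Let $Z$ be the set of their ends. The vertices of $Z$ have pairwise non-touching legs in $Q$. So a minimal induced tree of $G'=G-(N[Q]\sm Z)$ containing three vertices of $Z$ would extend to an $S_{t,t,t}$. Hence $(Q,Z)$ has a listed decomposition.

By (R1), it suffices to consider a component $D_1$ of $(R\cap M)\sm S(Q)$. If the component of $V_0\sm S(Q)$ containing $D_1$ touches $Q$, then $D_1$ is good. Otherwise, by (R2), it suffices to consider a component $D_2$ of $D_1\sm\Sigma$.

Choose $u\in D_2$, and let $M'$ be the component of $V_0\sm(S(Q)\cup\Sigma_{T(u)})$ containing $D_2$. This is a $c_2$-region that does not touch $Q$. By Fact~\ref{local} it lies in a particle. If $M'$ touches at most six vertices of $P$, use $(**)$.

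Otherwise $M'$ touches two nonadjacent vertices of one segment. Deleting a vertex between them leaves two touched paths with peripheral ends. By Theorem~\ref{esd}$(ii)$, $M'$ touches no other segment. If this segment lies in $P'$, it is shorter than $P'$ and induction applies to $M'$. If not, it is disjoint from $P'$. Then $M\cap M'$ does not touch $P$, and $(**)$ applies to its components. This proves the Claim.

\medskip
Now consider pairs $(P,K)$, where $P$ is an induced path in $V_0$ with last vertex $z$, and $K$ is a component of $V_0\sm(N[P-z]\cup\{z\})$ in which $z$ has a neighbor. We show by induction on $|K|$ that each $c_1$-region $R_0\subseteq K$ is good.

Each component $K'$ of $K\sm N(z)$ is a component of $V_0\sm N[P]$. It has a neighbor $z'\in K\cap N(z)$, and $(Pz',K')$ is a smaller pair. A component of $R_0\sm S(z)$ either touches $z$ or lies in some $K'$. In the first case it is good because $z$ is resolved, and in the second by the Claim. So $R_0$ is good by (R1).

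Finally, choose $z$ in a component of $V_0$, delete $S(z)$, and use the pairs with $P=z$ and (R1). \qed

\begin{lemm}\label{structure}
If $\mathcal L$ contains $\{x\}$ for all $x\in I$, then every component of $G$ is in $\Cl_{t+2}(V,\mathcal L)$.
\end{lemm}

{\bf Proof.} Every $x\in I$ is resolved, with $S(x)=N(x)$. Ranks are at most $t+1$. So it suffices to prove the following by induction on $j$: if the vertices of a closed set $V_0$ that are unresolved for $\mathcal L$ have rank less than $j$, then all components of $V_0$ are in $\mathcal C=\Cl_j(V_0,\mathcal L)$.

Let $X$ be the set of vertices unresolved for $\mathcal C$. Its rank is less than $j$. Suppose $X\ne\emptyset$, so that $j\ge1$, and apply Lemma~\ref{reset}. Let $D$ be a component of $V_0\sm S$ touching $y$, and let $V_1=D\sm(S'\cup U)$. Resolved vertices remain resolved in $V_1$. So the vertices of $V_1$ unresolved for $\mathcal C$ have rank less than $j-1$. By induction and (R3), $D\in\mathcal C$. Thus $y$ is resolved, a contradiction.

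Hence $X=\emptyset$, and Lemma~\ref{gyarfas} applies. \qed

\subsection{Two lemmas on bipartite subgraphs}\label{sec:two}

\begin{lemm}\label{tree}
Given an $S_{1,t,t}$-free bipartite graph with sides $J$ and $J'$, one can compute in polynomial time a tree whose nodes and edges are labelled by subsets of $J$ of bounded size, with the following properties. The label of an edge is contained in the labels of its ends. If $Z=\{v\}$ with $v\in J$, or $Z=N(x)\ne\emptyset$ with $x\in J'$, then the nodes and edges whose labels meet $Z$ form a nonempty subtree.
\end{lemm}

{\bf Proof.} Ignore isolated vertices of $J'$. We use the previous results for this bipartite graph with $I=J$. Call a set {\em small} if it lies in $N(R')$ for some $R'\subseteq J$ of bounded size. Cheap sets are small, since at most two interfaces at a host vertex are nonempty, and if there are two they lie on opposite sides. Tame sets are small by Observation~\ref{dominate}.

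We claim that each $R\subseteq J$ with $|R|\ge2$ has a {\em balanced} small set, one whose deletion leaves at most $|R|/2$ vertices of $R$ in each component. Suppose not, and let $\mathcal L$ consist of all sets with at most $|R|/2$ vertices of $R$. We show by induction on $j$ that $\Cl_j(V_0,\mathcal L)=\mathcal L$ whenever $N(V_0)$ is small. This contradicts Lemma~\ref{structure}.

Suppose a rule yields a region $D\notin\mathcal L$. For (R1) or (R3), the set $N(D)\cup S$ or $N(D)\cup S\cup U$ is balanced and small.

For (R2), take a maximal set $T$ of host vertices such that $D\sm\Sigma_T$ has a component $D'\notin\mathcal L$, and take a host vertex $x\notin T$. Then $N(D')\cup\Sigma_x$ is balanced. The set $D'$ meets an edge atom, as otherwise it avoids $\Sigma$. Since each host vertex has at most two nonempty interfaces, the edge atoms met by $D'$ form a path or cycle in $H$, joined at vertices outside $T$. At most two further edge atoms contain neighbors of $D'$. Hence $N(D')$ lies in the union of $N(D)$ and four sets $\Sigma_y$, and is small. This proves the claim, with $|R'|\le c$, say.

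Build the tree recursively from pairs $(C,R)$ of disjoint subsets of $J$, starting with $(J,\emptyset)$. We maintain that $|R|\le2c+2$, and that each $x\in J'$ with neighbors both inside and outside $C$ has a neighbor in $R$.

In the subgraph induced by $C\cup R\cup J'$, find $R'$ for $R$ by exhaustive search, taking $R'=\emptyset$ if $|R|\le1$. Add a vertex of $C$ to $R'$, and create a node labelled $R\cup R'$. For each component $K$ of this subgraph minus $N(R')$ that meets $C\sm R'$, recurse on
\[
\big((C\cap K)\sm R',\ (R\cap K)\cup R'\big).
\]
Label the edge to this child by the second set. Both invariants are preserved, and they give the stated properties. \qed

\medskip
Let $U$ be tame, and put $\theta_i=\nu(U)+1+i$. A {\em chain} for $U$ consists of sets $I=P_0\supseteq P_1\supseteq\cdots$ and $V=Y_0\supseteq Y_1\supseteq\cdots$, together with sets $F_i$ and $M_i$ for $i\ge1$, such that:
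\begin{itemize}
\item $F_i\subseteq U\cap Y_{i-1}$ is independent, $|F_i|=\theta_i$, and each vertex of $P_i$ sees at most one vertex of $F_i$;
\item $M_i\subseteq I$ has one vertex of each type occurring in $I$, where the type of a vertex records its neighbors in $F_1\cup\dots\cup F_i$ and which of $P_1,\ldots,P_i$ contain it;
\item $Y_i$ avoids $F_i$, $N(M_i)$ and all vertices with two neighbors in $F_i$;
\item $\nu_{P_i}(U\cap Y_i)<\theta_i$. (This also holds for $i=0$.)
\end{itemize}

\begin{lemm}\label{chain}
The length of a chain is bounded in terms of $t$ and $\nu(U)$.
\end{lemm}

{\bf Proof.} Suppose not. Keep only the vertices of the sets $F_i$ and $M_i$, and apply K\"onig's lemma. This gives an infinite chain in a countable $S_{1,t,t}$-free graph. The types ensure that the following property persists: among any $\theta_e$ independent vertices of $\bigcup_{i>e}F_i$, two have a common neighbor in $P_e$.

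Say that $u$ is {\em $e$-linked} to a set $Z$ if at least $5t$ vertices of $Z$ have a common neighbor with $u$ in $P_e$. A {\em stock} is a family of sets $F_i'\subseteq F_i$, for infinitely many $i$, whose sizes tend to infinity.

Given a stock and $e$, scan its sets with $i>e$ and $|F'_i|\ge10t\theta_e$ in increasing order. Select a set if at least half of its vertices are $e$-linked to no previously selected set.

Fewer than $\theta_e$ sets are selected. Otherwise, choose one such unlinked vertex from each of the first $\theta_e$ selected sets, going from last to first. Each vertex already chosen sees at most one candidate, and shares a neighbor in $P_e$ with fewer than $5t$ candidates. So we obtain $\theta_e$ independent vertices with no common neighbors in $P_e$, a contradiction.

By the pigeonhole principle, there are a selected set and a new stock, inside the later sets of the old one, all of whose vertices are $e$-linked to this selected set. Start with $e=b_0=0$, and repeat with $e$ equal to the index of the set just obtained. This gives $b_0<b_1<\cdots$ and sets $E_g\subseteq F_{b_g}$ such that, for $g<g'$, every vertex of $E_{g'}$ is $b_{g-1}$-linked to $E_g$.

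For $g=2t+4,2t+2,\ldots,2$ in this order, we choose
\begin{itemize}
\item $u_g\in E_g$ missing all previously chosen vertices;
\item for $g<2t+4$, a common neighbor $x_g\in P_{b_{g-1}}\cap M_{b_{g+2}}$ of $u_g$ and $u_{g+2}$;
\item a neighbor $x'_g\in P_{b_{g-2}}\cap M_{b_g}$ of $u_g$, which exists because $u_g$ is linked to $E_{g-1}$.
\end{itemize}
At most $3t+3<5t$ vertices have been chosen before $u_g$, and each sees at most one vertex of $E_g$. So the choice is possible. Since $Y_i$ avoids $N(M_i)$, the vertex $x_g$ misses $u_{g'}$ for $g'>g+2$, and $x'_g$ misses $u_{g'}$ for $g'>g$.

Thus $u_2x_2u_4\ldots u_{2t+4}$ is an induced path on $2t+3$ vertices, with a pendant vertex $x'_g$ at each $u_g$. This graph contains $S_{1,t,t}$. \qed

\begin{fact}\label{extend}
Consider a chain of length $i$, an explicit $Y\subseteq Y_i$, and $A\subseteq P_i\cap Y$ with $\nu_A(U\cap Y)\ge\theta_{i+1}$. Then the chain can be extended so that $A\subseteq P_{i+1}\cap Y_{i+1}$ and $Y_{i+1}\subseteq Y$ is explicit.

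Consequently, for each $A\subseteq I$ there is an explicit $Y\supseteq A$ with $\nu_A(U\cap Y)$ bounded.
\end{fact}

{\bf Proof.} Choose $P_{i+1}$ maximal subject to $A\subseteq P_{i+1}\subseteq P_i$ and $\nu_{P_{i+1}}(U\cap Y)\ge\theta_{i+1}$, and let $F_{i+1}$ witness this inequality. There is some $x\in P_i\sm P_{i+1}$. Obtain $Y_{i+1}$ from $Y$ by deleting $N(x)$ and the sets required in the definition of a chain. No vertex of $A$ is deleted. Maximality gives $\nu_{P_{i+1}}(U\cap Y_{i+1})<\theta_{i+1}$. The last assertion follows by extending as long as possible and using Lemma~\ref{chain}. \qed

\subsection{Operations on lists}

From now on, $G$ has positive integer weights $w$ of total $W$, and $I$ is its {\em unique} maximum weight independent set. A {\em list} is a family of independent sets. It {\em captures} a vertex set $C$ if one of its members contains $I\cap C$. For $A\subseteq I$, let $\partial A$ be the set of vertices with a neighbor in $A$ and a neighbor in $I\sm A$.

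\begin{fact}\label{exchange}
If $A\subseteq I\cap X$ and $X\cap\partial A=\emptyset$, then every maximum weight independent set $J$ of $X$ contains $A$.
\end{fact}

{\bf Proof.} Let $J_1=J\cap N[A]$. The set $(I\sm A)\cup J_1$ is independent, so $w(J_1)<w(A)$ unless $J_1=A$. The set $(J\sm J_1)\cup A$ is also independent and lies in $X$. \qed

\medskip
A {\em frame} for a closed set $C$ is a pair $(Y,U)$, where $Y\supseteq I\cap C$ is explicit, $U$ is tame, and $Y\cap N(C)\subseteq U$. Note that $\partial(I\cap C)\subseteq N(C)$. If $C\subseteq V_0$, and $B$ is a union of components of $V_0\sm S$ with $S$ cheap, then $(Y\sm S,U)$ is a frame for both $C$ and $C\cap B$.

Let $\kappa$ be a constant exceeding all bounded quantities in the proofs below. None of those quantities depends on $\kappa$. We use three operations on a list $L$.

\medskip
{\bf Union.} The list ${\rm Union}(L)$ consists of the sets $\opt((J\cup J')\cap Y)$, for all $J,J'\in L$ and all $\kappa$-explicit $Y$.

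\begin{fact}\label{union}
If a closed set $C$ has a frame, and $I\cap C\subseteq J\cup J'$ with $J,J'\in L$, then ${\rm Union}(L)$ captures $C$.
\end{fact}

{\bf Proof.} Let $(Y,U)$ be the frame. By Observation~\ref{dominate}, $U\cap(J\cup J')\subseteq N(R)$ for some bounded $R\subseteq I$. Use $Y\sm N(R)$ and Fact~\ref{exchange}. \qed

\medskip
{\bf Match.} For each listed decomposition of some $G'$ and each $\kappa$-explicit $Y\subseteq V(G')$, the list ${\rm Match}(L)$ contains one set, built separately in each component $C$ of $Y$. For each particle $P$, take in each component $Z$ of $P\cap C$ a heaviest set $J\cap Z$ with $J\in L$. Their total weight is the value of $P$. Find a selection of maximum value, and take the union of the sets chosen for its particles.

\begin{fact}\label{match}
Let $C$ be a closed component of such a set $Y$. If $L$ captures every component of $C\sm\Sigma$, then the set built for $Y$ contains $I\cap C$.
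\end{fact}

{\bf Proof.} The particles in the selection of $I\cap C$ avoid $\Sigma$. So this selection has value at least $w(I\cap C)$. Since $C$ is closed, $I\cap C$ is the unique optimum of $C$. \qed

\medskip
{\bf Filter.} The third operation has an output whose size is independent of $|L|$.

\begin{lemm}\label{filter}
Given $L$, a vertex set $Y$ and an independent set $J'$, one can compute in time polynomial in $n$, $W$ and $|L|$ a list ${\rm Filter}(L,J',Y)$ of size $Wn^{O(1)}$ with the following property. Let $A^*\subseteq A\subseteq I\cap Y$ and $U=Y\cap(\partial A\cup\partial A^*)$. Suppose that
\[
A^*\subseteq J',\qquad J'\cap U=\emptyset,\qquad \nu_{A^*}(U)<\kappa,
\]
and that $L$ captures $A$. Then ${\rm Filter}(L,J',Y)$ captures $A$.
\end{lemm}

{\bf Proof.} Replace $J'$ and all members of $L$ by their intersections with $Y$. Call an independent set $J\subseteq Y$ {\em reduced} if it is a maximum weight independent set of $J\cup J'$. For every independent $J\subseteq Y$, the set $\opt(J\cup J')$ is reduced.

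For a reduced $J$, compute the tree of Lemma~\ref{tree} for the sides $J\sm J'$ and $J'\sm J$. Introduce a variable $\xi_v$ for each $v\in V$, and put $g_Z=1-\prod_{v\in Z}(1-\xi_v)$. Define
\[
\chi_J=\sum_{\text{nodes}}g_{\text{label}}-\sum_{\text{edges}}g_{\text{label}},
\qquad f_J=\prod_{i=1}^{\kappa}(i-\chi_J).
\]
The degree of $f_J$ is at most a constant, so all $f_J$ lie in a rational vector space of dimension $n^{O(1)}$.

Let $\xi^*$ be the indicator vector of $U\cup N(A^*)$, which the algorithm does not know. Call $J$ {\em valid} if $J$ avoids $U\cup N(A^*)$. Every independent set containing $A$ is valid, and so is $J'$. We claim:
\begin{quote}
A reduced $J$ is valid if and only if $f_J(\xi^*)\ne0$.
\end{quote}
If $J$ is valid, then $\chi_J(\xi^*)=0$. Otherwise let $B=J\cap(U\cup N(A^*))$, a nonempty subset of $J\sm J'$. Partition $B$ into the classes of the equivalence relation generated by having a common neighbor in $A^*$.

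Every class $Z$ meets $U$. If it did not, all neighbors of $Z$ in $I$ would lie in $A^*$. Their total weight exceeds $w(Z)$, by the uniqueness of $I$, and their neighbors in $J$ all lie in $Z$. Exchanging $Z$ for them would improve $J$ within $J\cup J'$.

So there are at most $\nu_{A^*}(U)<\kappa$ classes. By Lemma~\ref{tree}, the nodes and edges whose labels meet a given class form a subtree. The number $\chi_J(\xi^*)$ counts the components of the union of these subtrees. It therefore lies between $1$ and $\kappa$, which proves the claim.

To {\em prune} a list of reduced sets, scan it by nonincreasing weight. Keep $J$ if $f_J$ is not in the span of the polynomials kept so far. This leaves $n^{O(1)}$ sets. By the claim, it preserves the maximum weight of a valid member.

Let $\mathcal F_0=\{J'\}$. Obtain $\mathcal F_{i+1}$ by pruning
\[
\mathcal F_i\cup\{\opt(\opt(J\cup J_0)\cup J') : J\in\mathcal F_i,\ J_0\in L\}.
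\]
Output $\mathcal F_0\cup\dots\cup\mathcal F_W$.

Let $J$ be a heaviest valid member of $\mathcal F_i$, and suppose $A\not\subseteq J$. Take $J_0\in L$ containing $A$. The sets $J$, $J_0$ and $J'$ all avoid $\partial A$. By Fact~\ref{exchange}, the set formed from $J$ and $J_0$ contains $A$ and is strictly heavier than $J$. It is valid, so the maximum weight of a valid member increases. This can happen at most $W$ times. \qed

\subsection{Compressing a list}

Given $L$, let $L_0$ consist of $\emptyset$ and all singletons. Let $L_{i+1}$ be the union of $L_i$, ${\rm Union}(L_i)$, and the lists ${\rm Filter}(L,J',Y)$ for all $J'\in L_i$ and all $\kappa$-explicit $Y$. Put ${\rm Compress}(L)=L_\kappa$. Its size is at most a polynomial in $n$ and $W$ that does not depend on $L$.

\begin{lemm}\label{compress}
If a closed set $C_0$ has a frame and $L$ captures $C_0$, then ${\rm Compress}(L)$ captures $C_0$.
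\end{lemm}

{\bf Proof.} The {\em level} of a set is the least $i$ such that $L_i$ captures it. We prove the following statement by induction on $j$.
\begin{quote}
Let $V_0$ be closed, with all components in $\Cl_j(V_0,\mathcal L)$. Let $C\subseteq V_0\cap C_0$ be closed, with frame $(Y,U)$. If the sets $C\cap B$ with $B\in\mathcal L$ have bounded level, then so does $C$.
\end{quote}
The lemma then follows from Lemma~\ref{structure}, with $V_0=V$ and with $\mathcal L$ consisting of $\emptyset$ and the singletons of $I$.

For fixed $j$, assume in addition that a chain for $U$ of length $i$ is given, with $I\cap C\subseteq P_i$ and $Y\subseteq Y_i$. This holds for $i=0$. We use downward induction on $i$, which is bounded by Lemma~\ref{chain}. Call $B\subseteq C$ {\em light} if $\nu_{I\cap B}(U\cap Y)\ge\theta_{i+1}$.

\medskip
(a) {\em A light closed set $B\subseteq C$ with a frame $(Y',U)$ has bounded level.}

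Extend the chain by Fact~\ref{extend} with $A=I\cap B$. Then apply the case $i+1$ to $B$ with the frame $(Y_{i+1}\cap Y',U)$. If the chain has maximum length, there is no light set.

\medskip
(b) {\em Let $B\subseteq C'\subseteq C$ be closed, and let $(Y',U)$ be a frame for both $B$ and $C'$. If $B$ has bounded level and $\nu_{I\cap B}(U\cap Y')<\theta_{i+1}$, then $C'$ has bounded level.}

Take $J'\supseteq I\cap B$ from a list $L_\ell$ with $\ell$ bounded. By Observation~\ref{dominate}, $J'\cap U\subseteq N(R)$ for some bounded $R\subseteq I$. Apply Lemma~\ref{filter} to $Y'\sm N(R)$, with $A=I\cap C'$ and $A^*=I\cap B$.

\medskip
Let $\mathcal L^*$ consist of $\mathcal L$ and all subsets of regions $D$ for which $C\cap D$ is light. By (a), $C\cap B$ has bounded level for every $B\in\mathcal L^*$.

\medskip
(c) {\em Let $C'\subseteq C$ be closed, with a frame $(Y',U)$ where $Y'\subseteq Y$. Let $S$ be cheap, and let $B$ be a union of components of $V_0\sm S$, each in $\mathcal L^*$. If $\nu_{I\cap C'\cap B}(U\cap Y')<\theta_{i+1}$, then $C'$ has bounded level.}

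Put $Y''=Y'\sm S$. Order the components of $B$, and let $B_m$ be the intersection of $C'$ with the union of the first $m$ of them. Choose $m\ge0$ least with $\nu_{I\cap B_m}(U\cap Y'')<\theta_{i+1}$. If $m>0$, then $B_{m-1}$ is light. So $B_m$ has bounded level, by (a) and Fact~\ref{union}. This is trivial if $m=0$. Now apply (b) with $Y''$.

\medskip
Suppose first that all components of $V_0$ are in $\mathcal L^*$. Then we are done by (a) if $C$ is light, and by (c) with $B=V_0$ if it is not.

Otherwise some region $D\notin\mathcal L^*$ is obtained from $\mathcal L^*$ by a single rule. The set $C'=C\cap D$ is not light. Delete from $Y$ the cheap set defining $D$. This gives a frame $(Y',U)$ for both $C$ and $C'$. By (b), it suffices to show that $C'$ has bounded level.

\medskip
{\bf Case 1: $D$ is obtained by (R1).} Apply (c) with $B=D\sm S$.

\medskip
{\bf Case 2: $D$ is obtained by (R2).} Apply Fact~\ref{local}$(iii)$ to $I\cap C'$ and $(U\cap Y')\sm N[Q]$. We get a bounded $T$ and a set $B$. The set $D\cap B$ is a union of components of $D\sm\Sigma_T$, each in $\mathcal L^*$.

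Put $Y''=Y'\sm(N[Q]\cup\Sigma_T)$. Every vertex of $U\cap Y''$ lies in $B$, and so do its neighbors in $I\cap C'$. Hence
\[
\nu_{I\cap C'\cap B}(U\cap Y'')=\nu_{I\cap C'}(U\cap Y'')<\theta_{i+1}.
\]
Apply (c) to $D\cap B$ and $Y''$.

\medskip
{\bf Case 3: $D$ is obtained by (R3).} Let $V_1=D\sm(S\cup U')$ be as in that rule. The set $C\cap V_1$ contains $I\cap C'$ and has the frame $(Y'\sm S,U\cup U')$. Apply the statement for $j-1$ to $V_1$, $\mathcal L^*$ and $C\cap V_1$, starting a new chain for $U\cup U'$. \qed

\subsection{The algorithm}

Start with the list $L$ consisting of $\emptyset$ and all singletons. In each {\em round}, add to $L$ the list
\[
{\rm Compress}\big(L\cup{\rm Union}(L)\cup{\rm Match}(L)\big).
\]
Each round adds at most a fixed polynomial number of sets. So polynomially many rounds take time polynomial in $n$ and $W$.

\begin{lemm}\label{rounds}
After $n^{O(1)}$ rounds, $L$ contains $I$.
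\end{lemm}

{\bf Proof.} We show by induction on $j$ that, if a closed set $V_0$ has a frame and all members of $\mathcal L$ are captured, then all members of $\Cl_j(V_0,\mathcal L)$ are captured $n^{O(1)}$ rounds later. There are polynomially many regions. So it suffices to treat one application of a rule, to a region $D$.

Suppose $B$ is a union of captured components of $D\sm(S\cup U)$, where $S$ is cheap and $U$ is tame. Add these components one at a time. All partial unions are closed and have frames with uniform bounds. By Fact~\ref{union} and Lemma~\ref{compress}, $B$ is captured within $n$ rounds. This handles (R1) and, after applying induction to $V_1$, also (R3).

For (R2), use Fact~\ref{extend} to choose a frame $(Y,U)$ for $D$ with $\nu_{I\cap D}(U\cap Y)$ bounded. We may assume that $Y$ avoids $N[Q]$. Take $T$ and $B$ from Fact~\ref{local}$(iii)$, applied to $I\cap D$ and $U\cap Y$. The set $D\cap B$ is captured as above.

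Let $C$ be a component of $Y\sm\Sigma_T$ that meets $D\sm B$. It avoids $B$, and hence avoids $U$ and $N(D)$. So $C\subseteq D$, and $C$ is closed because $I\cap D\subseteq Y$. By Fact~\ref{match}, a single member of ${\rm Match}(L)$ contains $I\cap C$ for all such $C$. Thus it captures the closed set $D\sm(B\cup\Sigma_T)$, which has a frame. By Lemma~\ref{compress} and Fact~\ref{union}, $D$ is captured two rounds later.

By Lemma~\ref{structure}, all components of $G$ are captured after $n^{O(1)}$ rounds. Their union is captured within $n$ more. A member of $L$ containing $I$ equals $I$. \qed

\medskip
The algorithm returns a heaviest member of $L$. If the optimum is not unique, it still runs within the same time bound and returns an independent set.

For a general input, first replace $w(v)$ by $(2n^2+1)w(v)+\gamma(v)$, with independent uniform $\gamma(v)\in\{1,\ldots,2n\}$. Every new optimum is an old optimum. By Theorem~\ref{isolation}, the new optimum is unique with probability at least $1/2$. Altogether we obtain:

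\begin{theo}\label{main}
Fix $t$. There is a randomized algorithm which, given an $S_{1,t,t}$-free graph with $n$ vertices and positive integer weights of total $W$, runs in time polynomial in $n$ and $W$ and returns an independent set that has maximum weight with probability at least $1/2$. If the optimum is unique, no randomness is needed. In particular, MIS can be solved in randomized polynomial time for $S_{1,t,t}$-free graphs.
\end{theo}

\section{Concluding remarks}

Every path and every $S_{1,i,j}$ is an induced subgraph of some $S_{1,t,t}$. Every other connected graph without an induced $S_{2,2,2}$ is covered by Alekseev's hardness result \cite{Ale}. Hence Theorem~\ref{main} gives a dichotomy.

\begin{theo}
Let $F$ be a connected graph with no induced $S_{2,2,2}$. If $F$ is a path or some $S_{1,i,j}$, then the decision version of MIS for $F$-free graphs is in {\rm RP}. Otherwise it is {\rm NP}-complete.
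\end{theo}

{\em Remark 1.} Theorem~\ref{main} also covers every disjoint union of paths and at most one $S_{1,i,j}$, since such a graph is an induced subgraph of some $S_{1,t,t}$. For arbitrary weights, rounding to multiples of $\varepsilon\max_v w(v)/n$ gives a randomized $(1-\varepsilon)$-approximation in time polynomial in $n$ and $1/\varepsilon$.

\medskip
{\em Remark 2.} We do not obtain a deterministic algorithm in general, nor an exact one for weights in binary. Both restrictions come from Lemma~\ref{filter}, whose number of steps is bounded only through $W$. For this reason ties cannot be broken lexicographically. The exponent of the running time is a very large function of $t$.

\medskip
{\em Remark 3.} The full conjecture is not proved here. The cases $S_{i,j,k}$ with $i,j,k\ge2$, and forbidden graphs with several subdivided claws, remain open in general. The short leg is essential in our proofs of Lemmas~\ref{explicit}, \ref{siblings} and~\ref{chain}.

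\end{document}
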